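\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=magenta,citecolor=cyan]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[Blow-up for one catalysed reversible reaction]{Finite time blow-up for one dimensional reaction-diffusion systems with one catalysed reversible reaction}
\author{Claude}
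\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mass dissipating reaction-diffusion systems on an interval have global bounded solutions under a cubic intermediate sum condition. We show that the structure of reversible chemistry cannot replace this growth condition, even if there is only one net reaction. Take any reversible reaction which preserves the number of molecules and has at least five species on each side. We let these species catalyse the reaction according to the law of mass action, keeping the conservation laws, the entropy and the detailed balance. For suitable catalytic pathways and constant diffusion coefficients, a smooth positive solution of the one dimensional Neumann problem blows up in finite time. The singularity is asymptotically discretely self-similar and survives the addition of lower order reactions. We also prove a Liouville theorem: on the line, one reversible reaction never has an exactly self-similar blow-up with bounded profile, whatever its order, its catalysts and the diffusion coefficients.
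\end{abstract}

\maketitle
\noindent{\small\textbf{Classification AMS 2020:} 35B44, 35B53, 35K57, 35Q92.}

\section{Introduction and main results}
\subsection{Problem setting and main results}
Let $\alpha,\beta\in\N_0^m$ be non-zero vectors with disjoint supports, and consider the reaction
\begin{equation}\label{reaction}
\alpha_1X_1+\dots+\alpha_mX_m\rightleftharpoons\beta_1X_1+\dots+\beta_mX_m
\end{equation}
with an equilibrium constant $K>0$. The reaction may run along finitely many pathways
\[
(\alpha+n)\cdot X\rightleftharpoons(\beta+n)\cdot X,\qquad n\in\N_0^m,
\]
in which the molecules $n\cdot X$ act as catalysts. The forward and backward rate constants are $k_n\ge0$ and $Kk_n$. Put $k(u)=\sum_nk_nu^n$. On $\Omega=(0,L)$, mass action kinetics and Fick's law lead to
\begin{equation}\label{sys}
\begin{cases}
\pa_tu_j-d_j\pa_{xx}u_j=f_j(u):=(\beta_j-\alpha_j)\,k(u)\,(u^\alpha-Ku^\beta),&x\in\Omega,\ t>0,\\
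\pa_xu_j(0,t)=\pa_xu_j(L,t)=0,&t>0,\\
u_j(x,0)=u_{j,0}(x),&x\in\Omega,
\end{cases}
\end{equation}
for $j=1,\dots,m$, with constants $d_j>0$. This is a detailed balanced network with a one dimensional stoichiometric subspace. It has $m-1$ conservation laws, and it is quasi-positive, that is, $f_j(u)\geq0$ if $u\in\R^m_+$ and $u_j=0$. It also satisfies the entropy inequality
\begin{equation}\label{entropy}
\sum_{j=1}^mf_j(u)\log(u_j/\bar u_j)\le0
\end{equation}
for every positive vector $\bar u$ with $\bar u^\alpha=K\bar u^\beta$. For the blow-up results we assume the following.
\begin{enumerate}[label=(H\arabic*),ref=H\arabic*]
\item\label{H1} (conservation of the number of molecules) $|\alpha|=|\beta|$, so that $\sum_jf_j=0$;
\item\label{H2} (enough species) each of $\alpha$ and $\beta$ has at least five non-zero entries.
\end{enumerate}

Our main result says that every such reaction can be catalysed into a singularity.

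\begin{theorem}[Blow-up in one dimension]\label{thm:main}
Assume \eqref{H1}--\eqref{H2} and let $K>0$. For every sufficiently large integer $p$ there are $d_1,\dots,d_m>0$ and a homogeneous polynomial $k$ of degree $p-|\alpha|$ with non-negative coefficients such that the following holds. For every $L>0$ there are smooth positive initial data for which the classical solution of \eqref{sys} has a finite maximal existence time $T$, and
\begin{equation}\label{rate}
C^{-1}(T-t)^{-\frac1{p-1}}\le u_j(L/2,t)\le\|u_j(t)\|_{L^\infty(\Omega)}\le C(T-t)^{-\frac1{p-1}}
\end{equation}
for all $0\le t<T$ and $j=1,\dots,m$.
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item Solutions depending on one coordinate give blow-up in $(0,L)\times\Omega'$ for any cross-section $\Omega'$, hence in every space dimension.
\item The threshold for $p$ is not explicit, and our $k$ contains many monomials. We do not decide whether blow-up in one dimension is possible with a single pathway, that is, with a monomial $k$. Theorem \ref{thm:liouville} below does cover that case.
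\end{itemize}
\end{remark}

The next theorem describes the singularity and allows further reactions.

\begin{theorem}[Profile and lower order reactions]\label{thm:profile}
In Theorem \ref{thm:main}, put $\gamma=1/(p-1)$. The coefficients $d_j$ and the polynomial $k$ can be chosen so that the following holds for some $\lambda\in(0,1)$ and $\theta\in(0,\gamma)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The equations in \eqref{sys} have a smooth solution $u^*$ on $\R\times(-\infty,0)$ with
\begin{equation}\label{dss}
\begin{gathered}
u^*(\lambda x,\lambda^2t)=\lambda^{-2\gamma}u^*(x,t),\\
C^{-1}\le(x^2+|t|)^{\gamma}u_j^*\le C,\qquad|\pa_xu^*|\le C(x^2+|t|)^{-\gamma-1/2}.
\end{gathered}
\end{equation}
\item Let $L>0$ and let $g:\R^m\to\R^m$ be a quasi-positive polynomial map of degree at most $p-2$. Then \eqref{sys}, with $f$ replaced by $f+g$, has a solution with smooth positive initial data which satisfies \eqref{rate} and
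\[
\|u(\cdot,t)-u^*(\cdot-L/2,t-T)\|_{L^\infty(\Omega)}\le C(T-t)^{-\theta}.
\]
\end{enumerate}
\end{theorem}

The solution $u^*$ is invariant only under a discrete group of scalings. This cannot be avoided. The following theorem needs neither \eqref{H1} nor \eqref{H2}.

\begin{theorem}[No self-similar blow-up]\label{thm:liouville}
Let $\alpha,\beta$ be as in \eqref{reaction}, let $K,d_j,\gamma>0$, and let $k$ be any polynomial which is non-negative on $\R^m_+$. Suppose that $U\in C^2(\R;\R_+^m)$ is bounded and that $|t|^{-\gamma}U(x/\sqrt{|t|})$ solves the equations in \eqref{sys} on $\R\times(-\infty,0)$. Then $U\equiv0$.
\end{theorem}

\subsection{State of the art}
The survey \cite{P} describes the classical theory of quasi-positive systems with control of mass. For quadratic nonlinearities, global classical solutions exist in all dimensions \cite{CGV,S,FMT}. Higher orders can be handled if the diffusion coefficients are close to each other \cite{CDF}, or if suitable intermediate sums of the nonlinearities grow slowly \cite{M}. One space dimension is more favourable. There, cubic nonlinearities were treated in \cite{GV,STY}, and \cite{STY} also covers cubic intermediate sums under an entropy inequality. Yang, Kostianko, Sun, Tang and Zelik \cite{YKSTZ} removed the entropy inequality by means of a non-concentration estimate in a Morrey space, and reached slightly super-cubic intermediate sums. Their paper is the starting point of the present one.

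Without restrictions on the growth, \eqref{entropy} gives global renormalized solutions \cite{F}. Pierre and Schmitt \cite{PS1,PS2} showed that control of mass alone does not prevent blow-up, and \cite{PS2} includes examples in dimension one. Their nonlinearities do not come from reversible mass action kinetics. Global classical solvability for complex balanced networks of high order is recorded as a major open problem in the recent work \cite{AKT}, where it is obtained with high probability after adding a transport noise.

Theorem \ref{thm:main} gives a negative answer when both the space dimension and the stoichiometric rank equal one. In particular, the intermediate sum condition in \cite{STY,YKSTZ} cannot be dropped even for these systems. Theorem \ref{thm:liouville} shows that the usual source of counterexamples, a self-similar ansatz, is not available for them.

\subsection{Key ideas}
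All species in \eqref{sys} are driven by one scalar function, the net rate $R=k(u)(u^\alpha-Ku^\beta)$. Up to a constant factor and a solution of the heat equation, $u_j$ is the heat potential $G_{d_j}*R$. Near a constant equilibrium, \eqref{entropy} requires $R$ to have the sign opposite to that of a sum $\sum_ia_iG_{d_i}*R$ plus a constant, where $a_i>0$.

\medskip
\emph{The first idea} is that a sum of heat kernels violates the maximum principle. We find a source $\phi\ge0$ whose potential at a later point is more than twice its maximum on $\supp\phi$. Chemically, the reaction runs forward at several sites which do not feel each other, and each site changes a different species. When these changes meet by diffusion, they overshoot the equilibrium. The process then repeats on a smaller scale with the reaction running backward.

\medskip
\emph{The second idea} turns this cycle into mass action kinetics. The cycle lives on a compact surface, the quotient of space-time by a scaling. Five heat potentials in general position serve as coordinates on the part of the surface where the reaction takes place. Each of them is carried by one reactant and one product with almost equal diffusion coefficients. The required rate factor can then be approximated by a Bernstein polynomial in these pairs, and such a polynomial has non-negative coefficients. The small gap between the diffusion coefficients in each pair makes all concentrations grow like $|t|^{-1/(p-1)}$. Raised to the power $p-1$, this slow growth supplies the acceleration which the cycle needs.

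\medskip
Prescribing a solution and reading off the nonlinearity is the strategy of \cite{PS1,PS2}. Making coefficients autonomous by using the solution as a system of coordinates is familiar from quasilinear parabolic systems, see \cite{SJ,Mo}. See also \cite{AEK} for singular solutions of parabolic equations in one dimension. The general position argument is Whitney's, and the passage to a bounded interval uses the Lyapunov--Perron method. The proof of Theorem \ref{thm:liouville} combines Kato's inequality with a monotone quantity for the Riccati equations of $U_j'/U_j$.

\subsection{Application}
Consider
\[
X_1+X_2+X_3+X_4+X_5\rightleftharpoons X_6+X_7+X_8+X_9+X_{10}
\]
with $K=1$, and take for $g$ in Theorem \ref{thm:profile} the uncatalysed reaction. We obtain blow-up for
\[
\pa_tu_j-d_j\pa_{xx}u_j=\mp(1+k(u))(u_1\cdots u_5-u_6\cdots u_{10}),
\]
with the minus sign for $j\le5$. The kinetic ordinary differential equation is a time change of the uncatalysed one, so it has exactly the same orbits and equilibria. More generally, take any mass action network on $X_1,\dots,X_m$ containing a reversible step which satisfies \eqref{H1}--\eqref{H2}. For suitable diffusion coefficients, catalysing this one step produces blow-up.

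\medskip
{\bf Organisation of the paper:} Section \ref{sec:prelim} studies heat potentials which are periodic under scaling. The cycle is built in Section \ref{sec:cycle}. In Section \ref{sec:proof} we construct $k$ and $u^*$ and pass to the interval, which proves Theorems \ref{thm:main} and \ref{thm:profile}. Theorem \ref{thm:liouville} is proved in Section \ref{sec:liouville}, independently of the rest.

\section{Preliminaries}\label{sec:prelim}
\subsection{Heat potentials and scaling}
We write $z=(x,t)$ and
\[
H=\{t\le0\}\setminus\{(0,0)\},\qquad\varrho(z)=x^2-t,\qquad S_\sigma z=(\sigma x,\sigma^2t).
\]
Given $\lambda\in(0,1)$, let $\MM$ be the quotient of $H$ by the group generated by $S_\lambda$. It is a compact smooth surface whose boundary corresponds to $t=0$. We identify $X=C(\MM)$ with the $S_\lambda$-invariant continuous functions on $H$. They are determined by their values on $\mathcal A=\{z\in H:1\le\varrho\le\lambda^{-2}\}$.

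Let $G_d(x,t)=(4\pi dt)^{-1/2}e^{-x^2/(4dt)}$ for $t>0$, and $G_d=0$ for $t\le0$. Convolutions are taken in space-time, and functions on $H$ are extended by zero. The \emph{drift} of $h\in X$ is
\begin{equation}\label{drift}
\ell_d(h)=\frac1{2|\log\lambda|}\int_{\mathcal A}G_d(-\zeta)\varrho(\zeta)^{-1}h(\zeta)\,d\zeta .
\end{equation}
The measure $G_d(-\zeta)\varrho^{-1}d\zeta$ is invariant under all $S_\sigma$. We write $\ell_d'=\pa_d\ell_d$.

\begin{lemma}\label{lem:pot}
There are compact operators $Q^\gamma_d:X\to X$, smooth in the operator norm with respect to $(d,\gamma)\in(0,\infty)\times[0,1/4]$, such that for $\gamma>0$
\begin{equation}\label{pot}
G_d*(\varrho^{-1-\gamma}h)=\varrho^{-\gamma}\big(\gamma^{-1}\ell_d(h)+Q^\gamma_dh\big)\quad\text{on }H.
\end{equation}
The $x$-derivative of this function is bounded by $C\varrho^{-\gamma-1/2}$. The operators $Q_d:=Q_d^0$ satisfy
\begin{equation}\label{diff}
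Q_dh(z)-Q_dh(z')=\int_H\big[G_d(z-\zeta)-G_d(z'-\zeta)\big]\frac{h(\zeta)}{\varrho(\zeta)}\,d\zeta+\ell_d(h)\log\frac{\varrho(z)}{\varrho(z')}.
\end{equation}
If $h$ is smooth and vanishes near $\pa\MM$, then $Q_dh$ and $Q_d'h:=\pa_dQ_dh$ are smooth on $\MM$.
\end{lemma}

\begin{proof}
Splitting $\{\varrho\ge1\}$ into the sets $S_\lambda^{-n}\mathcal A$, $n\geq 0$, we write the left side of \eqref{pot} as
\begin{equation}\label{split}
\int_HJ(z,\zeta)h(\zeta)\,d\zeta+\frac1{1-\lambda^{2\gamma}}\int_{\mathcal A}G_d(-\zeta)\varrho^{-1-\gamma}h\,d\zeta,
\end{equation}
where
\[
J(z,\zeta)=\big[G_d(z-\zeta)-\mathbf 1_{\{\varrho(\zeta)\ge1\}}G_d(-\zeta)\big]\varrho(\zeta)^{-1-\gamma}.
\]
The kernel $G_d$ and its $d$-derivatives are smooth off the origin and homogeneous of degree $-1$ under $S_\sigma$, while $|\{\varrho<s\}\cap H|=Cs^{3/2}$. Let $z\in\mathcal A$. Then $J(z,\cdot)$ has an integrable singularity at $\zeta=z$, is $O(\varrho^{-1-\gamma})$ at the origin, and is $O(\varrho^{-2-\gamma})$ at infinity. Hence $J(z,\cdot)$ and all its derivatives in $(d,\gamma)$ are continuous functions of $(z,d,\gamma)$ with values in $L^1(H)$, for $|\gamma|<1/2$. By the Arzel\`a--Ascoli theorem, the first term in \eqref{split} is a smooth family of compact operators $X\to C(\mathcal A)$. The second term has rank one, and it has a simple pole at $\gamma=0$ with residue $\ell_d(h)$. By scaling, $\varrho^\gamma G_d*(\varrho^{-1-\gamma}h)$ belongs to $X$. This proves \eqref{pot}.

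The kernel $\pa_xG_d$ has degree $-2$ and is locally integrable. This gives the derivative bound on $\mathcal A$, and then on $H$ by scaling. Subtracting the values of \eqref{pot} at $z$ and $z'$ and letting $\gamma\to0$ gives \eqref{diff}.

Finally, the integral $W(z)$ in \eqref{diff} is defined on $\R^2\setminus\{0\}$. There it solves $(\pa_t-d\pa_{xx})W=h/\varrho$ and $(\pa_t-d\pa_{xx})\pa_dW=\pa_{xx}W$. If $h$ is smooth and vanishes near $\pa\MM$, the zero extension of $h/\varrho$ is smooth off the origin. So are $W$ and $\pa_dW$, by interior regularity.
\end{proof}

\subsection{Auxiliary results}
For a quasi-positive polynomial nonlinearity, a bounded mild solution of the Neumann problem with positive continuous data is unique, positive, and smooth after the initial time, see e.g.\ \cite{P}. We also use the classical fact that the Bernstein polynomials
\[
B_N\kappa(\xi)=\sum_{n\in\{0,\dots,N\}^5}\kappa(n/N)\prod_{i=1}^5\binom N{n_i}\xi_i^{n_i}(1-\xi_i)^{N-n_i}
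\]
of a smooth function $\kappa$ converge to $\kappa$ in $C^1([0,1]^5)$.

\begin{lemma}\label{lem:ift}
Let $F_n$ and $F$ be $C^1$ maps between Banach spaces, defined near $x_0$, such that $F_n\to F$ and $F_n'\to F'$ uniformly. Suppose that $F(x_0)=0$ and that $F'(x_0)$ has a bounded right inverse $J$. Then, for large $n$, $F_n$ has a zero $x_n$, and $x_n\to x_0$.
\end{lemma}

\begin{proof}
On a fixed small ball and for large $n$, the map $y\mapsto y-F_n(x_0+Jy)$ has Lipschitz constant at most $1/2$. Its value at $0$ tends to $0$. So it has a fixed point $y_n\to0$.
\end{proof}

\section{A reaction cycle across the scales}\label{sec:cycle}
The aim of this section is the following proposition. In it, $h_0/\varrho$ plays the role of the net rate, and (i) is the sign condition imposed by the entropy inequality.

\begin{proposition}\label{pro:cycle}
There are $\lambda\in(0,1)$, distinct numbers $D_1,\dots,D_5>0$, weights $a_1,\dots,a_5>0$, disjoint compact sets $\Sigma_\pm$ in the interior of $\MM$, and $h_0\in C^\infty(\MM)$ supported in $\Sigma=\Sigma_+\cup\Sigma_-$ with the following properties. Write
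\[
w[h]=(Q_{D_i}h)_{i=1}^5,\qquad\boldsymbol\ell(h)=\big(\ell_{D_i}(h),\ell'_{D_i}(h)\big)_{i=1}^5\in\R^{10}.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $\Sigma_\pm$ we have $\pm h_0\ge0$ and $\pm\sum_ia_iw_i[h_0]<0$.
\item $\boldsymbol\ell(h_0)=0$, and $\boldsymbol\ell$ maps $C_c^\infty(\{h_0>0\})$ onto $\R^{10}$.
\item The map $w[h_0]:\MM\to\R^5$ is an immersion at every point of $\Sigma$, and $w[h_0](z)\ne w[h_0](z')$ for all $z\in\Sigma$ and $z'\in\MM\setminus\{z\}$.
\end{enumerate}
\end{proposition}

\subsection{Failure of the maximum principle}

\begin{lemma}\label{lem:overshoot}
There are distinct $D_i>0$, weights $a_i>0$, and $0\le\phi\in C_c^\infty(\{t<0\})$, $\phi\not\equiv0$, such that $V=\sum_{i=1}^5a_iG_{D_i}*\phi$ satisfies
\begin{equation}\label{overshoot}
2V(z)<V(0,0)\quad\text{for all }z\in\supp\phi.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\psi\in C_c^\infty((\R\setminus\{0\})\times(-1,0))$ with $0\le\psi\le1$ and $(G_1*\psi)(0,0)\geq9/10$. This is possible since $\psi\equiv1$ on the strip would give the value $1$. For $t\le0$ and all $d>0$,
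\begin{equation}\label{crude}
0\le G_d*\psi\le\min\{1,Cd^{-1/2}\}.
\end{equation}
For large $\Lambda$ put
\[
D_i=\Lambda^{4i},\quad a_i=\Lambda^i,\quad\psi_j(x,t)=\Lambda^{2j}\psi(\Lambda^{-j}x,\Lambda^{2j}t),\quad\phi=\sum_{j=1}^5a_j^{-1}\psi_j.
\]
Scaling gives $(G_{D_i}*\psi_j)(x,t)=(G_{D_i/D_j}*\psi)(\Lambda^{-j}x,\Lambda^{2j}t)$. For $i\ne j$, \eqref{crude} therefore yields
\[
\frac{a_i}{a_j}G_{D_i}*\psi_j\le\Lambda^{i-j}\min\{1,C\Lambda^{-2(i-j)}\}\le C/\Lambda.
\]
Thus, uniformly for $t\le0$,
\[
V=\sum_{i=1}^5V_i+O(1/\Lambda),\qquad V_i(x,t)=(G_1*\psi)(\Lambda^{-i}x,\Lambda^{2i}t).
\]
In particular $V(0,0)\ge9/2-o(1)$ as $\Lambda\to\infty$.

Let $(x,t)\in\supp\psi_j$. If $i>j$, then $\Lambda^{2i}t\le-c\Lambda^2<-1$, so $V_i=0$. If $i<j$, then $|\Lambda^{-i}x|\ge c\Lambda$, so $V_i=o(1)$. Since $V_j\le1$, we get $V\le1+o(1)$ on $\supp\phi$.
\end{proof}

We now repeat $\phi$ on all scales with alternating signs. Let $\mu>0$ be so small that the sets $S_\mu^n(\supp\phi)$, $n\in\Z$, lie in disjoint time intervals. Put $\lambda=\mu^2$ and
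\[
\tilde h=\sum_{n\in\Z}(-1)^n(\varrho\phi)\circ S_\mu^{-n}\in C^\infty(\MM).
\]
Let $\Sigma_+$ and $\Sigma_-$ be the images in $\MM$ of $\supp\phi$ and $S_\mu(\supp\phi)$.

\begin{lemma}\label{lem:alternate}
If $\mu$ is small enough, then $\boldsymbol\ell(\tilde h)=0$ and $\tilde h$ satisfies Proposition \ref{pro:cycle}\textup{(i)}.
\end{lemma}

\begin{proof}
We have $\tilde h\circ S_\mu=-\tilde h$. By \eqref{pot} and scaling, $\gamma^{-1}\ell_d(\tilde h)+Q_d^\gamma\tilde h$ has the same antisymmetry. Letting $\gamma\to0$, we obtain $\ell_d(\tilde h)=0$ and $(Q_d\tilde h)\circ S_\mu=-Q_d\tilde h$ for every $d$. In particular $\boldsymbol\ell(\tilde h)=0$.

Let $E=\sum_ia_iw_i[\tilde h]$, $z\in\supp\phi$ and $b_n=V(S_\mu^{-n}z)$. By \eqref{diff},
\[
2E(z)=E(z)-E(S_\mu z)=\sum_{n\in\Z}(-1)^n(b_n-b_{n-1}).
\]
For $n\ge1$ the point $S_\mu^{-n}z$ is earlier than $\supp\phi$, so $b_n=0$. For $n\le-1$ we have $b_n=V(0,0)+O(\mu^{|n|})$. Hence $2E(z)=2V(z)-V(0,0)+O(\mu)$, which is negative for small $\mu$ by \eqref{overshoot}. The sign on $\Sigma_-$ follows from the antisymmetry.
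\end{proof}

\subsection{General position}
Fix such a $\mu$ and an open rectangle $O$ with $\overline O\subset\{\phi>0\}$. Let $Y\subset X$ consist of the functions
\[
\hat\eta=\sum_{n\in\Z}(\varrho\eta)\circ S_\lambda^n,\qquad\eta\in C_c^\infty(O).
\]

\begin{lemma}\label{lem:indep}
Let $z$ be an interior point of $\MM$, let $z'\in\MM\setminus\{z\}$, and let $e\ne0$ be a tangent vector at $z$. Then each of the linear maps
\[
h\mapsto\big(\boldsymbol\ell(h),\,w[h](z)-w[h](z')\big),\qquad h\mapsto\big(\boldsymbol\ell(h),\,\pa_ew[h](z)\big)
\]
sends $Y$ onto $\R^{15}$.
\end{lemma}

\begin{proof}
Choose representatives of $z,z'$ in $H$. Put $z_n=(x_n,t_n)=S_\lambda^nz$ and $z'_n=(x_n',t_n')=S_\lambda^nz'$. By \eqref{drift}, $2|\log\lambda|\,\ell_d(\hat\eta)=(G_d*\eta)(0,0)$. By \eqref{diff}, up to a multiple of $\ell_d(\hat\eta)$,
\[
Q_d\hat\eta(z)-Q_d\hat\eta(z')=\sum_n\big[(G_d*\eta)(z_n)-(G_d*\eta)(z_n')\big].
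\]
Suppose that the first map is not onto. Then there are $b_i,b_i',b_i''$, not all zero, with
\begin{equation}\label{relation}
\sum_ib_i\sum_n\big[G_{D_i}(z_n-\zeta)-G_{D_i}(z_n'-\zeta)\big]+\sum_i\big[b_i'G_{D_i}(-\zeta)+b_i''\pa_dG_{D_i}(-\zeta)\big]=0
\end{equation}
for almost all $\zeta=(y,\tau)\in O$. Fix $\tau$ in the time interval of $O$ such that
\begin{equation}\label{tau}
\tau\ne t\quad\text{and}\quad D_j|\tau|\ne D_i(t-\tau)\qquad\text{for all $i,j$ and all negative }t\in\{t_n,t_n':n\in\Z\}.
\end{equation}
Only countably many $\tau$ are excluded. The left side of \eqref{relation} is continuous near this time and entire in $y$. Indeed, the brackets are $O(\lambda^n)$ as $n\to+\infty$, and they vanish or have Gaussian decay as $n\to-\infty$, locally uniformly for $y\in\mathbb C$. So \eqref{relation} holds for all $y\in\R$.

As functions of $y$, the terms have the following form:
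\[
G_d((x,t)-\zeta)=e^{d(t-\tau)\pa_y^2}\delta_x\quad(t>\tau),\qquad\pa_dG_d(-\zeta)=|\tau|\,e^{d|\tau|\pa_y^2}\delta_0''.
\]
Consider the numbers $s$ for which $e^{s\pa_y^2}$ occurs in a term with a non-zero coefficient. The sequence $D_i(t_n-\tau)$ increases strictly to $D_i|\tau|$, and $D_i(t'_n-\tau)$ either does the same or equals $D_i|\tau|$. Hence there is a smallest such number $s_0>0$, and it is isolated. By \eqref{tau}, the terms with $s=s_0$ are of one of two kinds.
\begin{itemize}
\item They come from $b_j'\delta_0+b_j''|\tau|\delta_0''$ for a single $j$.
\item They come from the smallest $D_i$ with $b_i\neq0$, and from the earliest of the points $z_n,z_n'$ later than $\tau$. There are one or two such points. If there are two, their positions differ because $z\ne z'$ in $\MM$.
\end{itemize}
In both cases \eqref{relation} reads $e^{s_0\pa_y^2}(\omega+v)=0$, where $\omega\ne0$ is a distribution with finite support and $v$ is a bounded continuous function. The heat semigroup is injective on tempered distributions. So $\omega=-v$, which is impossible.

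For the second map write $e=(e_1,e_2)$. The first bracket in \eqref{relation} is then replaced by $(\lambda^ne_1\pa_x+\lambda^{2n}e_2D_i\pa_{xx})G_{D_i}(z_n-\zeta)$, for $\tau$ different from all $t_n$. The same argument applies, with a non-zero combination of $\delta'_{x_n}$ and $\delta''_{x_n}$ in the second case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:cycle}]
Let $Y_0=Y\cap\ker\boldsymbol\ell$. By Lemmas \ref{lem:alternate} and \ref{lem:indep}, properties (i) and (ii) hold for $\tilde h+h$ whenever $h\in Y_0$ is small in $X$. It remains to achieve (iii).

We use the following observation. Let $\mathcal C$ be a compact subset of a manifold of dimension at most four, possibly with boundary. Let $\Gamma(\omega,h)\in\R^5$ be smooth in $\omega$ and affine in $h\in Y_0$, with $\Gamma(\omega,\cdot)$ onto for every $\omega\in\mathcal C$. By compactness, there is a finite dimensional $Y_1\subset Y_0$ on which $\Gamma(\omega,\cdot)$ is onto for all $\omega$ in a neighbourhood of $\mathcal C$. Over this neighbourhood, the zeros of $\Gamma$ form a manifold of dimension less than $\dim Y_1$. Its projection to $Y_1$ has measure zero. So $\Gamma(\cdot,h)$ has no zero on $\mathcal C$ for some arbitrarily small $h\in Y_1$.

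First apply this to $\Gamma=\pa_ew[\tilde h+h](z)$ on the unit tangent bundle over $\Sigma$, using Lemma \ref{lem:indep}. We obtain $h_1\in\tilde h+Y_0$ close to $\tilde h$ such that $w[h_1]$ is an immersion on $\Sigma$. Then there is $\eps>0$ such that every map $C^1$-close to $w[h_1]$ separates $z\in\Sigma$ from all $z'$ with $0<\operatorname{dist}(z,z')<\eps$. Now apply the observation to $\Gamma=w[h_1+h](z)-w[h_1+h](z')$ on the compact set $\{z\in\Sigma,\ \operatorname{dist}(z,z')\ge\eps\}$. Since $Y_1$ is finite dimensional, $w[h]$ is small in $C^1$ for small $h\in Y_1$. The function $h_0=h_1+h$ has all the required properties.
\end{proof}

The last step also shows that property (iii) is stable under $C^1$-small changes of the map.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:profile}}\label{sec:proof}
Theorem \ref{thm:main} is the case $g=0$ of Theorem \ref{thm:profile}(ii).

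\subsection{Pairs of species}
By \eqref{H2}, we may number the species so that $X_1,\dots,X_5$ are reactants and $X_6,\dots,X_{10}$ are products. For $U,V\in\R^5$ define $\mathbf u(U,V)\in\R^m$ by
\[
\mathbf u_i=\alpha_iU_i,\qquad\mathbf u_{i+5}=\beta_{i+5}V_i\qquad(i=1,\dots,5).
\]
For every further reactant we set $\mathbf u_j=\alpha_jU_1$, and for every further product $\mathbf u_j=\beta_jV_1$. (In \eqref{reaction} it is understood that each of the $m$ species occurs on one of the two sides.) Then
\[
\Delta(U,V):=\mathbf u^\alpha-K\mathbf u^\beta=\alpha^\alpha\prod_{i=1}^5U_i^{A_i}-K\beta^\beta\prod_{i=1}^5V_i^{B_i},
\]
with integers $A_i,B_i\ge1$. By \eqref{H1}, $\sum A_i=\sum B_i=|\alpha|$.

For $c,\vartheta>0$ put $c_i=c\,(A_i/\vartheta+B_i)/a_i$ and $\mathbf c=(c_i)$. The product $\prod c_i^{A_i-B_i}$ does not depend on $c$, and it is bounded above and below by positive constants as $\vartheta$ varies. So we can fix $\vartheta$ with
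\[
\alpha^\alpha\vartheta^{|\alpha|}\prod_ic_i^{A_i-B_i}=K\beta^\beta,\qquad\text{that is,}\qquad\Delta(\vartheta\mathbf c,\mathbf c)=0 .
\]
For bounded $w\in\R^5$ and large $c$, the sign of $\Delta(\vartheta\mathbf c-w,\mathbf c+w)$ is then the sign of
\[
\sum_i\Big[A_i\log\Big(1-\frac{w_i}{\vartheta c_i}\Big)-B_i\log\Big(1+\frac{w_i}{c_i}\Big)\Big]=-\frac1c\sum_ia_iw_i+O(c^{-2}).
\]
By Proposition \ref{pro:cycle}(i), we can fix $c$ so large that $w=w[h_0]$ satisfies
\begin{equation}\label{signs}
-c_i<w_i<\vartheta c_i\ \text{ on }\MM,\qquad\pm\Delta(\vartheta\mathbf c-w,\mathbf c+w)>0\ \text{ on }\Sigma_\pm.
\end{equation}

Next we give the cycle a small drift. By Proposition \ref{pro:cycle}(ii), there is $\eta\in C_c^\infty(\{h_0>0\})$ with $\boldsymbol\ell(\eta)=(0,-c_i)_{i=1}^5$. Put $h_*=h_0+\delta\eta$, so that
\begin{equation}\label{driftstar}
\ell_{D_i}(h_*)=0,\qquad\ell'_{D_i}(h_*)=-\delta c_i.
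\end{equation}
We fix $\delta>0$ so small that $\sgn h_*=\sgn h_0$, and that $w[h_*]$ satisfies \eqref{signs} and Proposition \ref{pro:cycle}(iii). From now on only $p$ varies.

\subsection{The limit problem}
For $h\in X$ near $h_*$ define
\[
\xi[h]=\Big(\frac{c_i+w_i[h]}{(1+\vartheta)c_i}\Big)_{i=1}^5,\qquad
\Theta[h]=\exp\Big(-\frac{Q'_{D_1}h}{\delta c_1}\Big)\,\Delta\big(\vartheta\mathbf c-w[h],\mathbf c+w[h]\big).
\]
Write $\xi_*=\xi[h_*]:\MM\to(0,1)^5$ and $\Theta_*=\Theta[h_*]$. Both are smooth by Lemma \ref{lem:pot}.

\begin{lemma}\label{lem:ext}
There is a linear, positivity preserving map $\mathcal E$ from the smooth functions on $\MM$ supported in $\Sigma$ to $C_c^\infty(\R^5)$ such that $(\mathcal E\psi)\circ\xi_*=\psi$ on all of $\MM$.
\end{lemma}

\begin{proof}
By Proposition \ref{pro:cycle}(iii), $\xi_*$ embeds an open neighbourhood $\mathcal U$ of $\Sigma$, and the compact sets $\xi_*(\Sigma)$ and $\xi_*(\MM\setminus\mathcal U)$ are disjoint. The tubular neighbourhood theorem gives an open set $\mathcal N\supset\xi_*(\Sigma)$ which misses $\xi_*(\MM\setminus\mathcal U)$, and a smooth map $\pi:\mathcal N\to\mathcal U$ with $\pi(\xi_*(z))=z$ whenever $\xi_*(z)\in\mathcal N$. Take $0\le\chi\in C_c^\infty(\mathcal N)$ equal to $1$ on $\xi_*(\Sigma)$, and put $\mathcal E\psi=\chi\,(\psi\circ\pi)$.
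\end{proof}

Let $\psi_*=h_*/\Theta_*$ on $\Sigma$ and $\psi_*=0$ elsewhere. By \eqref{signs}, $\psi_*$ is smooth and non-negative. It is positive exactly on $\mathcal O=\{h_*\neq0\}$. For $\psi\in C_c^\infty(\mathcal O)$ put $\kappa_\psi=\mathcal E(\psi_*+\psi)$ and
\[
F(h,\psi)=\Big(h-\kappa_\psi(\xi[h])\,\Theta[h],\ \big(\ell_{D_i}(h),\,\ell'_{D_i}(h)+\delta c_i\big)_{i=1}^5\Big)\in X\times\R^{10}.
\]
By Lemma \ref{lem:ext} and \eqref{driftstar}, $F(h_*,0)=0$.

\begin{lemma}\label{lem:onto}
There is a finite dimensional space $Z\subset C_c^\infty(\mathcal O)$ such that $F'(h_*,0):X\times Z\to X\times\R^{10}$ has a bounded right inverse.
\end{lemma}

\begin{proof}
The derivative is $(h,\psi)\mapsto(h-\mathcal Kh-\Theta_*\psi,\,\boldsymbol\ell(h))$, where
\[
\mathcal Kh=\Theta_*\nabla\kappa_0(\xi_*)\cdot\xi'[h_*]h+\kappa_0(\xi_*)\,\Theta'[h_*]h.
\]
The operator $\mathcal K$ is compact by Lemma \ref{lem:pot}. Outside $\mathcal O$ we have $\kappa_0(\xi_*)=0$. Since $\kappa_0\ge0$ on $\R^5$, also $\nabla\kappa_0(\xi_*)=0$ there. Hence $\mathcal Kh$ vanishes outside $\mathcal O$ for every $h$.

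Let $(\varphi,b)\in X\times\R^{10}$. By Proposition \ref{pro:cycle}(ii), there is $\eta\in C_c^\infty(\mathcal O)$ such that $h=\varphi+\eta$ satisfies $\boldsymbol\ell(h)=b$. The continuous function $\eta-\mathcal Kh$ vanishes outside $\mathcal O$, so it is a uniform limit of functions $\Theta_*\psi$ with $\psi\in C_c^\infty(\mathcal O)$. Thus the derivative has dense range on $X\times C_c^\infty(\mathcal O)$. Its range on $X\times\{0\}$ is closed and has finite codimension. Finitely many $\psi$ therefore make it onto. The resulting operator is Fredholm, so it has a bounded right inverse.
\end{proof}

\subsection{Construction of the catalytic pathways}

\begin{proof}[Proof of Theorem \ref{thm:profile}\textup{(i)}]
For a large integer $p$ put
\[
\gamma=\frac1{p-1},\qquad\eps=\frac{(1+\vartheta)\gamma}\delta,\qquad N=\lfloor\sqrt p\rfloor,\qquad q=p-|\alpha|-5N.
\]
Then $N\gamma\to0$ and $q\gamma\to1$ as $p\to\infty$. We take
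\[
d_i=D_i+\eps,\qquad d_{i+5}=D_i\qquad(i=1,\dots,5).
\]
Further reactants get the coefficient $d_1$, and further products get $d_6$. For $\psi\in Z$ define
\begin{equation}\label{kdef}
k_\psi(u)=(y_1+y_6)^q\sum_{n\in\{0,\dots,N\}^5}\kappa_\psi(n/N)\prod_{i=1}^5\binom N{n_i}y_{i+5}^{n_i}\,y_i^{N-n_i},
\end{equation}
where
\[
y_i=\frac{u_i}{(1+\vartheta)c_i\alpha_i},\qquad y_{i+5}=\frac{u_{i+5}}{(1+\vartheta)c_i\beta_{i+5}}.
\]
This polynomial is homogeneous of degree $p-|\alpha|$. For small $\psi\in Z$ we have $\psi_*+\psi\ge0$, and then its coefficients are non-negative for every $p$.

For $h$ near $h_*$ set
\[
U_i[h]=\vartheta c_i-Q^\gamma_{D_i+\eps}h,\qquad V_i[h]=c_i+Q^\gamma_{D_i}h,
\]
and, with $U=U[h]$ and $V=V[h]$,
\[
F_p(h,\psi)=\bigg(h-k_\psi(\mathbf u(U,V))\,\Delta(U,V),\ \Big(\ell_{D_i}(h)-\gamma c_i,\ \frac{\ell_{D_i+\eps}(h)-\ell_{D_i}(h)}\eps+\delta c_i\Big)_{i=1}^5\bigg).
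\]
We claim that $F_p\to F$ in $C^1$ on a fixed neighbourhood of $(h_*,0)$ in $X\times Z$. For the finite dimensional part this follows from the smoothness of $\ell_d$ in $d$. For the first component, note that
\[
\sigma_i:=\frac{U_i+V_i}{(1+\vartheta)c_i}=1-\frac\gamma{\delta c_i}T_ih,\qquad T_i=\frac{Q^\gamma_{D_i+\eps}-Q^\gamma_{D_i}}\eps,
\]
and that \eqref{kdef} becomes
\[
k_\psi(\mathbf u(U,V))=\sigma_1^q\,(\sigma_1\cdots\sigma_5)^N\,(B_N\kappa_\psi)\Big(\frac{V_1}{U_1+V_1},\dots,\frac{V_5}{U_5+V_5}\Big).
\]
By Lemma \ref{lem:pot}, $T_i\to Q'_{D_i}$ in the operator norm. So the following limits hold in $C^1$ as maps of $h$:
\[
\sigma_1^q\to\exp\Big(-\frac{Q'_{D_1}h}{\delta c_1}\Big),\qquad\sigma_i^N\to1,\qquad U\to\vartheta\mathbf c-w[h],\qquad V\to\mathbf c+w[h].
\]
Moreover $B_N\kappa_\psi\to\kappa_\psi$ in $C^1([0,1]^5)$, and $\kappa_\psi$ is affine in the finite dimensional parameter $\psi$. This proves the claim.

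By Lemmas \ref{lem:ift} and \ref{lem:onto}, for every large $p$ the map $F_p$ has a zero $(h,\psi)$, which tends to $(h_*,0)$. Thus $k=k_\psi$ has non-negative coefficients, and $U_i,V_i$ are positive on $\MM$ by \eqref{signs}. The last ten equations and the choice of $\eps$ give
\[
\ell_{D_i}(h)=\gamma c_i,\qquad\ell_{D_i+\eps}(h)=-\gamma\vartheta c_i.
\]
With $R=\varrho^{-1-\gamma}h$, formula \eqref{pot} now reads
\[
\varrho^{-\gamma}V_i=G_{D_i}*R,\qquad\varrho^{-\gamma}U_i=-G_{D_i+\eps}*R.
\]
Hence $u^*=\varrho^{-\gamma}\mathbf u(U,V)$ solves $\pa_tu_j^*-d_j\pa_{xx}u_j^*=(\beta_j-\alpha_j)R$ in the sense of distributions for $t<0$. By homogeneity, the identity $\gamma p=1+\gamma$ and the first component of $F_p=0$,
\[
k(u^*)\big((u^*)^\alpha-K(u^*)^\beta\big)=\varrho^{-\gamma p}h=R.
\]
So $u^*$ solves the equations in \eqref{sys}, and it is smooth for $t<0$ by parabolic regularity. The properties \eqref{dss} follow from the positivity of $U_i,V_i\in X$ and from Lemma \ref{lem:pot}.
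\end{proof}

\subsection{Passage to a bounded interval}
Now $p$ is fixed. Let $\DD=\operatorname{diag}(d_j)$ and $\BB=f'(u^*)$, and use the maximum norm on $\R^m$. By \eqref{dss},
\begin{equation}\label{Bbound}
|\BB|\le C/\varrho,\qquad\BB\circ S_\lambda=\lambda^{-2}\BB.
\end{equation}
For $\theta\in(0,\gamma)$ let $\mathcal F$ be the space of continuous maps $\varphi:\R\times[-1,0)\to\R^m$ with
\[
\|\varphi\|_{\mathcal F}=\sup|t|^{1+\theta}|\varphi|<\infty .
\]
For $v_0\in C_b=C_b(\R;\R^m)$ and $h\in\mathcal F$, let $\HH(v_0,h)$ be the mild solution of $\pa_tv-\DD\pa_{xx}v=h$ with $v(\cdot,-1)=v_0$. Then
\begin{equation}\label{Hbound}
|\HH(v_0,h)|\le C|t|^{-\theta}\big(\|v_0\|_\infty+\|h\|_{\mathcal F}\big).
\end{equation}

\begin{lemma}\label{lem:linear}
For some $\theta\in(0,\gamma)$, the operator $(v_0,h)\mapsto h-\BB\HH(v_0,h)$ from $C_b\times\mathcal F$ to $\mathcal F$ has a bounded right inverse $\mathcal R$.
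\end{lemma}

\begin{proof}
It suffices to find a mild solution of
\begin{equation}\label{lin}
\pa_tv-\DD\pa_{xx}v=\BB v+\varphi,
\end{equation}
depending linearly on $\varphi\in\mathcal F$, with $|v|\le C|t|^{-\theta}\|\varphi\|_{\mathcal F}$. We can then take $\mathcal R\varphi=(v(\cdot,-1),\BB v+\varphi)$.

Put $v_n(x)=v(\lambda^nx,-\lambda^{2n})$ and $\rho=\lambda^{-2\theta}>1$. By \eqref{Bbound} and scaling, \eqref{lin} gives
\[
v_{n+1}=\mathcal Tv_n+\varphi_n,\qquad\|\varphi_n\|_\infty\le C\rho^n\|\varphi\|_{\mathcal F}.
\]
Here $\varphi_n$ is linear in $\varphi$, and $\mathcal T:C_b\to C_b$ is the homogeneous evolution from $t=-1$ to $t=-\lambda^2$ followed by the dilation. For $\BB=0$ this operator has norm at most $1$. The Duhamel term due to $\BB$ is compact. Indeed, by \eqref{Bbound} it maps the unit ball to a set of uniformly Lipschitz functions which decay uniformly at infinity. So the spectrum of $\mathcal T$ outside the closed unit disc consists of isolated eigenvalues. We choose $\theta$ so that the circle of radius $\rho$ misses it.

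Let $\Pi_-$ and $\Pi_+$ be the Riesz projections for the parts of the spectrum inside and outside this circle. The sequence
\[
v_n=\sum_{0\le l<n}\mathcal T^{n-1-l}\Pi_-\varphi_l-\sum_{l\ge n}\mathcal T^{n-1-l}\Pi_+\varphi_l
\]
solves the recursion and satisfies $\|v_n\|_\infty\le C\rho^n\|\varphi\|_{\mathcal F}$. By Gronwall's lemma on the intervals $[-\lambda^{2n},-\lambda^{2n+2}]$, the solution of \eqref{lin} starting from $v_0$ has the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}\textup{(ii)}]
Let $\sigma=\lambda^{-n}$ with $n$ large, and $r=\sigma L/2$. We first solve the Neumann problem on $(-r,r)\times(-1,0)$ with nonlinearity $f+g_r$, where $g_r(u)=\sigma^{-2\gamma p}g(\sigma^{2\gamma}u)$. Since $\deg g\le p-2$, the coefficients of $g_r$ are $O(r^{-4\gamma})$. Constants below do not depend on $r$.

Let $\pi_r:\R\to[-r,r]$ be the folding map, which is the identity on $[-r,r]$ and is even about $\pm r$. Then $\HH_r(v_0,h)=\HH(v_0\circ\pi_r,h\circ\pi_r)$ solves the Neumann problem on $(-r,r)$ with data $(v_0,h)$, and it obeys \eqref{Hbound}. Moreover,
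\begin{equation}\label{fold}
\|\BB(\HH_r-\HH)\|_{C_b\times\mathcal F\to\mathcal F}\le Cr^{-2}.
\end{equation}
Indeed, $|\BB|\le Cr^{-2}$ for $|x|\ge r/2$. For $|x|\le r/2$ we use $|\BB|\le C/|t|$ and gain a factor $e^{-r^2/C}$ in \eqref{Hbound}, because the data of $\HH_r-\HH$ vanish on $[-r,r]$.

Let $b$ solve $\pa_tb=\DD\pa_{xx}b$ on $(-r,r)\times(-1,0)$ with $b(\cdot,-1)=0$ and $\pa_xb=-\pa_xu^*$ at $x=\pm r$. By \eqref{dss} and comparison with multiples of $e^{d_j(t+1)}\cosh x/\sinh r$, we have $|b|\le Cr^{-1-2\gamma}\le Cr^{-4\gamma}$. Extend $b$ to $\R$ by $\pi_r$.

We look for a solution of the form
\[
u=u^*+v,\qquad v=b+\HH_r(v_0,h),\qquad(v_0,h)=\mathcal R\varphi.
\]
It solves the Neumann problem if $h=f(u^*+v)-f(u^*)+g_r(u^*+v)$. We impose this on all of $\R\times[-1,0)$. With $\mathcal G(v)=f(u^*+v)-f(u^*)-\BB v$, it is equivalent to
\begin{equation}\label{fixed}
\varphi=\BB(\HH_r-\HH)\mathcal R\varphi+\BB b+\mathcal G(v)+g_r(u^*+v).
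\end{equation}
Recall that $|u^*|\le C|t|^{-\gamma}$ and $\gamma(p-2)=1-\gamma$. For $|v|,|\tilde v|\le|t|^{-\theta}$ we therefore have
\begin{gather*}
|\mathcal G(v)-\mathcal G(\tilde v)|\le C|t|^{\gamma-1}(|v|+|\tilde v|)\,|v-\tilde v|,\\
|g_r(u^*+v)|+|g_r'(u^*+v)|\le Cr^{-4\gamma}|t|^{-1}.
\end{gather*}
Since $\theta<\gamma$, these bounds and \eqref{fold} show that the right side of \eqref{fixed} has Lipschitz constant at most $1/2$ on a fixed small ball of $\mathcal F$, for large $r$. Its value at $\varphi=0$ is $O(r^{-4\gamma})$. So \eqref{fixed} has a solution, and
\begin{equation}\label{vsmall}
|v|\le Cr^{-4\gamma}|t|^{-\theta}.
\end{equation}

At $t=-1$ and for $|x|\le r$, we get $u_j\ge C^{-1}r^{-2\gamma}-Cr^{-4\gamma}>0$ if $r$ is large. Thus $u$ is a positive classical solution on $[-r,r]\times(-1,0)$. By \eqref{dss} and \eqref{vsmall},
\[
C^{-1}|t|^{-\gamma}\le u_j(0,t)\le\|u_j(t)\|_{L^\infty(-r,r)}\le C|t|^{-\gamma}.
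\]
Finally, let $T=\sigma^{-2}/2$. The function $\sigma^{2\gamma}u(\sigma(x-L/2),\sigma^2(t-T))$ solves the problem with nonlinearity $f+g$ on $\Omega\times[0,T)$ and has smooth positive initial data. The scaling by $\sigma=\lambda^{-n}$ leaves $u^*$ unchanged, so all assertions follow.
\end{proof}

\section{Proof of Theorem \ref{thm:liouville}}\label{sec:liouville}

\begin{proof}
Put $\nu=\beta-\alpha$ and $R=k(U)(U^\alpha-KU^\beta)$. The equations at $t=-1$ read
\begin{equation}\label{ode}
\gamma U_j+\frac y2U_j'-d_jU_j''=\nu_jR,\qquad y\in\R.
\end{equation}
In particular $U$ is real analytic. If $R\equiv0$, then $e^{-y^2/(4d_j)}U_j'$ is non-decreasing. As $U_j$ is bounded, this forces $U_j'\equiv0$, and then $U_j\equiv0$. So we assume $R\not\equiv0$ and look for a contradiction. From now on only indices with $\nu_j\ne0$ are considered.

\smallskip
\emph{Step 1: Riccati equations.} The loss term in $\nu_jR$ contains the factor $U_j$, so $\nu_jR\ge-CU_j$. Since $U_j\not\equiv0$ by \eqref{ode}, the strong maximum principle gives $U_j>0$. The function $q_j=U_j'/U_j$ solves
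\begin{equation}\label{riccati}
q_j'=g_j-\frac{\nu_jR}{d_jU_j},\qquad g_j:=\frac{\gamma}{d_j}+\frac{yq_j}{2d_j}-q_j^2=(q_j^+-q_j)(q_j-q_j^-),
\end{equation}
where
\[
q_j^\pm(y)=\frac y{4d_j}\pm\sqrt{\frac{y^2}{16d_j^2}+\frac\gamma{d_j}}.
\]
Note that $q_j^-<0<q_j^+$ and $(q_j^\pm)'>0$.

We have $q_j'\le C_0+yq_j/(2d_j)-q_j^2$ for some $C_0>0$. Suppose that $C_0+yq_j/(2d_j)<0$ at some $y>0$. Then this inequality and $q_j'\le-q_j^2$ persist to the right, and $q_j$ reaches $-\infty$ at a finite point, which is impossible. Hence $q_j\ge-C/y$ for $y>0$, and
\[
\int_1^Y|q_j|\,dy\le\log\frac{U_j(Y)}{U_j(1)}+2C\log Y\le C'(1+\log Y).
\]
The same argument applies for $y<0$. Consequently
\begin{equation}\label{ends}
\liminf_{y\to+\infty}\sum_j|q_j|=\liminf_{y\to-\infty}\sum_j|q_j|=0.
\end{equation}

Let $E=\log K+\sum_j\nu_j\log U_j$. Then $RE\le0$, and $E\not\equiv0$ because $R\not\equiv0$. Also $g_j\not\equiv0$, since $q_j\equiv q_j^+$ or $q_j\equiv q_j^-$ would contradict \eqref{ends}. By analyticity, the zeros of $E$ and of the $g_j$ form a locally finite set $\mathcal Z$.

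\smallskip
\emph{Step 2: a monotone quantity.} Define the continuous functions
\[
\Psi_j=\begin{cases}
2q_j^+-q_j,&q_j>q_j^+,\\
q_j,&q_j^-\le q_j\le q_j^+,\\
2q_j^--q_j,&q_j<q_j^-.
\end{cases}
\]
They satisfy $|\Psi_j|\le|q_j|$. Outside $\mathcal Z$ we have $\Psi_j'=\sgn(g_j)q_j'+e_j$, where $e_j=0$ if $g_j>0$, and $e_j=2(q_j^\pm)'>0$ if $g_j<0$. By \eqref{riccati} and $RE\le0$, outside $\mathcal Z$,
\[
\Psi_j'\ge|g_j|-\frac{|\nu_j||R|}{d_jU_j}+e_j,\qquad|E|''=\sgn(E)\sum_j\nu_jg_j+|R|\sum_j\frac{\nu_j^2}{d_jU_j}.
\]
For $\Phi=|E|'+\sum_j|\nu_j|\Psi_j$ the reaction terms cancel, and we get
\begin{equation}\label{mono}
\Phi'\ge\sum_j\big(|\nu_jg_j|+\sgn(E)\nu_jg_j\big)+\sum_j|\nu_j|e_j\ge0\quad\text{outside }\mathcal Z.
\end{equation}
At the zeros of $E$, the jumps of $|E|'$ are non-negative. So $\Phi$ is non-decreasing on $\R\setminus\mathcal Z$. Since $|\Phi|\le2\sum_j|\nu_jq_j|$, \eqref{ends} implies $\Phi\equiv0$.

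\smallskip
\emph{Step 3: conclusion.} Take any point outside $\mathcal Z$. Every term in \eqref{mono} vanishes there. From $e_j=0$ we get $g_j>0$, and then $\sgn(E)\nu_j<0$ for all $j$. This is impossible, because $\nu$ has entries of both signs.
\end{proof}

\end{document}
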